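\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[scale=0.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}

\title[An upper bound theorem for levels]{An upper bound theorem for levels in oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the following extension of McMullen's upper bound theorem, conjectured by Linhart in 1994: An arrangement of $n$ halfspaces in $\mb{R}^d$ has at most as many vertices of level at most $k$ as the arrangement of hemispheres dual to a cyclic polytope. The theorem holds for every uniform affine oriented matroid, realizable or not. We also prove the spherical form of the conjecture, due to Eckhoff and Welzl, for faces of every dimension when $n>(d+2)k$.
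\end{abstract}

\maketitle

\section{Introduction}

McMullen's upper bound theorem \cite{mcmullen} says that among the polytopes in $\mb{R}^d$ with $n$ facets, the dual of a cyclic polytope has the most vertices. A polytope is just one cell in the arrangement of its defining halfspaces, and the same question can be asked about the layers of cells around it. Given $n$ closed halfspaces in $\mb{R}^d$, or $n$ closed hemispheres in $\mb{S}^d$, the {\em level} of a point is the number of them that do not contain it. All arrangements in this paper are in general position.

Clarkson and Shor \cite{CS} showed that for fixed $d$ there are $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil})$ vertices of level at most $k$. The candidate for the exact maximum is the {\em cyclic arrangement}, which consists of the hemispheres
\[\{x\in \mb{S}^d \: : \: x_0+x_1i+\dots+x_di^d\geq 0\}, \qquad i=1,\dots,n.\]
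Let $c_k(n,d)$ be the number of its vertices of level at most $k$. For $0\leq k\leq n-d-1$ and $0\leq j\leq d$ put
\[u_{j,k}=\binom{n-d-1-k+j}{j}\binom{d-j+k}{k}.\]
Then (see Lemma \ref{neighborly})
\begin{equation}\label{cyclic}
c_k(n,d)=\sum_{j=0}^{\lfloor d/2\rfloor}u_{j,k}+\sum_{j=0}^{\lfloor (d-1)/2\rfloor}u_{j,k}.
\end{equation}
The following conjecture goes back to Eckhoff \cite{eckhoff}, Linhart \cite{linhart} and Welzl \cite{welzl}. Its affine form is Linhart's.

\begin{conjecture}[Generalized upper bound conjecture]\label{GUBC}
Let $0\leq k\leq (n-d-2)/2$. There are at most $c_k(n,d)$ vertices of level at most $k$
\begin{enumerate}
\item[(a)] in every arrangement of $n$ halfspaces in $\mb{R}^d$;
\item[(b)] in every arrangement of $n$ hemispheres in $\mb{S}^d$.
\end{enumerate}
\end{conjecture}

When the hemispheres have a common point, (b) is a statement about the $(\leq k)$-facets of a point set in $\mb{R}^d$. In this form it is known for $d=2$ \cite{AG,peck} and $d=3$ \cite{welzl}. Linhart \cite{linhart} proved (a) for $d\leq 4$, and Streltsova and Wagner \cite{SW} settled the case $n=d+4$. To our knowledge, the best general result is the following \cite{wagner}.

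\begin{theorem}[Wagner]\label{wagner}
Part {\em (a)} holds with the bound $2c_k(n,d)$, and part {\em (b)} holds with the bound $4c_k(n,d)$.
\end{theorem}

We improve Theorem \ref{wagner} in two ways.

\begin{enumerate}
\item The bounds become {\em exact}. We prove (a) in full, and we prove (b) when $n>(d+2)k$.

\item The halfspaces are replaced by an {\em oriented matroid}, as Holmsen \cite{holmsen} did for B\'{a}r\'{a}ny's colorful Carath\'{e}odory theorem. Wagner's argument orders the vertices by a linear function. No such order need exist in an oriented matroid, where an objective function may have directed cycles \cite[Chapter 10]{OMS}.
\end{enumerate}

\subsection{Oriented matroids and levels}
We refer to \cite{OMS} for the theory of oriented matroids. Let $\mc M$ be a uniform oriented matroid of rank $d+1$ on a set $V$ of $n\geq d+1$ elements. Its nonzero covectors are called {\em faces}. For a face $\sigma$, let $\sigma^+$, $\sigma^-$ and $\sigma^0$ be the sets of elements of $V$ on which $\sigma$ is positive, negative and zero. The {\em level} of $\sigma$ is $|\sigma^-|$ and its {\em dimension} is $d-|\sigma^0|$. Faces of dimension $0$ are {\em vertices}. We call $\mc M$ {\em neighborly} if every set of at most $\lfloor d/2\rfloor$ elements is the zero set of a face of level $0$. The cyclic arrangement is neighborly, as one sees from the polynomials $\prod_{i\in Z}(t-i)^2$.

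A {\em uniform affine oriented matroid} of dimension $d$ on $V$ is a uniform oriented matroid of rank $d+1$ on $V\cup\{g\}$. The extra element $g$ plays the role of the hyperplane at infinity. The {\em affine faces} are the covectors with $\sigma_g=+$, and $\sigma^+$, $\sigma^-$, $\sigma^0$ always denote subsets of $V$. Every arrangement of halfspaces in general position gives such an object.

\subsection{Main results}
In the statements below $d\geq1$, $n\geq d+1$ and $0\leq k\leq n-d-1$.

\begin{theorem}\label{affine}
A uniform affine oriented matroid of dimension $d$ on $n$ elements has at most $c_k(n,d)$ affine vertices of level at most $k$. In particular, Conjecture \ref{GUBC}{\em (a)} is true.
\end{theorem}

The bound is attained by halfspaces whenever $n>(d+2)k$; see the end of Section \ref{secsphere}.

\begin{theorem}\label{sphere}
Let $\mc M$ be a uniform oriented matroid of rank $d+1$ on $n$ elements.
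\begin{enumerate}
\item If $n>(d+2)k$, then in every dimension $\mc M$ has at most as many faces of level at most $k$ as the cyclic arrangement. Every neighborly oriented matroid attains these bounds.
\item If $k\leq n-d-2$, then $\mc M$ has at most $\min\{2,\frac{n}{n-d-k}\}\, c_k(n,d)$ vertices of level at most $k$.
\end{enumerate}
\end{theorem}

We do not settle Conjecture \ref{GUBC}(b) in the remaining range $k\geq n/(d+2)$.

Theorem \ref{affine} has a dual form which counts the simplices in Carath\'{e}odory's theorem, together with those that narrowly miss the given point.

\begin{corollary}\label{bary}
Let $0\leq k\leq d$ and $x\in\mb{R}^d$.
\begin{enumerate}
\item Let $P$ be a set of $n\geq d+2$ points such that $P\cup\{x\}$ is in general position. Then $P$ spans at most $c_k(n,n-d-1)$ simplices of dimension $d$ in which $x$ has at most $k$ negative barycentric coordinates.
\item Draw $d+1$ points independently from a distribution with a density. The probability that $x$ has at most $k$ negative barycentric coordinates with respect to them is at most $2^{-d}\sum_{i=0}^k\binom{d+1}{i}$.
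\end{enumerate}
\end{corollary}

For $k=0$ these are theorems of B\'{a}r\'{a}ny \cite{barany} and of Wagner and Welzl \cite{WW}.

As in \cite{holmsen}, the proofs start from the Folkman--Lawrence representation, which turns convexity into acyclicity. We label the faces by monomials, following Novik, Postnikov and Sturmfels \cite{NPS}, and count them with the $h$-matrix of Mulmuley \cite{mulmuley} and Wagner \cite{wagner}. The new step is to regard the labelled complex as a complex of line bundles on a product of two projective spaces. For one particular twist its cohomology splits into a part of low level and a part of high level. Line bundles on such products were used in a related way by Eisenbud and Schreyer \cite{ES} to construct pure resolutions. For halfspaces there is also an elementary proof, which we give in Section \ref{sechalf}.

\section{Preliminaries}

\subsection{Topological representation}
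By the Folkman--Lawrence theorem \cite{folkman}, the faces of a uniform oriented matroid of rank $d+1$ are the cells of a regular cell decomposition of $\mb{S}^d$, cut out by pseudospheres. A face $\tau$ lies in the closure of $\sigma$, written $\tau\leq\sigma$, if it arises from $\sigma$ by changing some entries to zero. By uniformity, every set of at most $d$ elements is the zero set of a face, and the zeros of a face can be changed arbitrarily to give another face.

For sets of elements $P$ and $Q$ consider the subcomplex
\[\Delta(P,Q)=\{\sigma \: : \: \sigma_i\leq 0 \text{ for } i\in P,\ \ \sigma_i\geq 0 \text{ for } i\in Q\}.\]
We need the following standard fact about intersections of closed pseudohemispheres \cite[Sections 4.3 and 5.1]{OMS}.

\begin{lemma}\label{ball}
If some face of $\Delta(P,Q)$ is nonzero on an element of $P\cup Q$, then $\Delta(P,Q)$ is a ball. Otherwise it is a sphere of dimension $d-|P\cup Q|$, and it is empty if this number is negative.
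\end{lemma}

\subsection{The $h$-matrix}
Let $X$ be a set of sign vectors on $V$, each with at most $d$ zeros, or a formal integer combination of such vectors. The polynomials $1+x$ and $x+y$ differ by the unit $1-y$ of $\mb{Q}[[y]]$. Hence there is a unique expansion
\[F_X(x,y):=\sum_{\sigma\in X}x^{|\sigma^0|}y^{|\sigma^-|}=\sum_{j=0}^d h_j^X(y)\,(1+x)^j(x+y)^{d-j}\]
with $h_j^X\in\mb{Q}[[y]]$. Define
\[H_{j,k}(X)=[y^k]\,\frac{h_j^X(y)}{1-y}.\]
The number of $\sigma\in X$ with $|\sigma^0|=d-m$ and $|\sigma^-|\leq k$ is then
\begin{equation}\label{faces}
\sum_{j=0}^d\sum_{i=0}^{\min(m,k)}\binom{d-j}{i}\binom{j}{m-i}H_{j,k-i}(X).
\end{equation}
For $m=0$ this is $\sum_j H_{j,k}(X)$. We write $H_{j,k}(\mc M)$ when $X$ is the set of all faces of $\mc M$.

For an affine oriented matroid, let $A$ be the set of affine faces and $E$ the set of faces with $\sigma_g=0$, both regarded as sign vectors on $V$. We work with the formal difference
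\[B=A-E.\]
The set $E$ consists of the faces of the contraction by $g$, a uniform oriented matroid of rank $d$. Let $q_0,\dots,q_{d-1}$ be the series $h_j$ of this contraction, formed with $d-1$ in place of $d$, and put $q_{-1}=q_d=0$.

\begin{lemma}[Dehn--Sommerville relations]\label{DS}
For $0\leq j\leq d$ we have
\[h_{d-j}^{\mc M}=h_j^{\mc M}\qquad\text{and}\qquad h_{d-j}^B=h_j^B-\frac{q_j-q_{j-1}}{1-y}.\]
\end{lemma}

\begin{proof}
A closed cell is a ball, so $\sum_{\tau\leq\sigma}(-1)^{\dim\tau}=1$ for every face $\sigma$. Multiply by $x^{|\sigma^0|}y^{|\sigma^-|}$ and sum over $\sigma$. The faces $\sigma\geq\tau$ together contribute $(x+y+1)^{|\tau^0|}y^{|\tau^-|}$, and we get
\[F_{\mc M}(x,y)=(-1)^dF_{\mc M}(-x-y-1,y).\]
The substitution $x\mapsto -x-y-1$ sends $1+x$ to $-(x+y)$ and $x+y$ to $-(1+x)$. This proves the first identity.

In the affine case sum only over $\sigma\in A$. Now $\tau$ runs over $A$ and $E$, and a face $\tau\in E$ has dimension $d-1-|\tau^0|$. Thus $F_A(x,y)=(-1)^dF_B(-x-y-1,y)$, which gives $h_j^A=h_{d-j}^B$. Multiplying the expansion of $F_E$ by $\big((1+x)-(x+y)\big)/(1-y)=1$ shows that $h_j^A-h_j^B=(q_{j-1}-q_j)/(1-y)$.
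\end{proof}

From now on we fix integers $e,f\geq0$ with $e+f=d$ and put
\[\alpha=n-d-1-k\geq 0.\]
A binomial coefficient $\binom{p+e}{e}$ is read as a polynomial in $p$.

\begin{lemma}\label{euler}
We have
\[H_{e,k}(X)=\sum_{\sigma\in X,\ |\sigma^-|\leq k}(-1)^{d-|\sigma^0|}\binom{\alpha-|\sigma^+|+e}{e}\binom{k-|\sigma^-|+f}{f}.\]
\end{lemma}

\begin{proof}
Since $|\sigma^+|=n-|\sigma^0|-|\sigma^-|$, both sides are linear functions of $F_X$. They depend only on its terms of degree at most $k$ in $y$. So it suffices to compare them on $y^\ell(1+x)^j(x+y)^{d-j}$ with $m:=k-\ell\geq 0$. The left side is $1$ if $j=e$ and $0$ otherwise. The right side is
\[\sum_{p=0}^j(-1)^p\binom{j}{p}\binom{e-1-m-p}{e}\ \cdot\ \sum_{i=0}^m(-1)^i\binom{d-j}{i}\binom{m-i+f}{f}.\]
The first factor is a $j$-th difference of a polynomial of degree $e$. It is $0$ for $j>e$ and $\binom{e-j-1-m}{e-j}$ for $j\leq e$. The second factor is $[t^m](1-t)^{e-j-1}$. For $j=e$ both factors are $1$. For $j<e$ the first factor vanishes when $m\leq e-j-1$, and the second vanishes when $m>e-j-1$.
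\end{proof}

\subsection{Neighborly oriented matroids}
The face numbers of neighborly arrangements are known (see \cite{SW,wagner}). We include a derivation which covers oriented matroids. Together with Lemma \ref{DS} and \eqref{faces} it gives \eqref{cyclic}.

\begin{lemma}\label{neighborly}
If $\mc M$ is neighborly, then $H_{j,k}(\mc M)=u_{j,k}$ for $j\leq d/2$ and $k\leq n-d-1$.
\end{lemma}

\begin{proof}
Give a pair of disjoint sets $Z,T\subset V$ the weight $(\frac{s}{1-s})^{|Z|}(\frac{t}{1-t})^{|T|}$. The weights add up to $w^n$, where $w=\frac{1-st}{(1-s)(1-t)}$. Let $\Sigma$ be the weighted sum of the Euler characteristics of the complexes $\Delta(Z,V-T)$. By Lemma \ref{ball} such a complex is a ball if $|Z|\leq d/2$ and $Z\cup T\neq V$. Hence $\Sigma\equiv w^n$ modulo the ideal generated by $s^{\lfloor d/2\rfloor+1}$ and the monomials of degree $n$.

Now compute $\Sigma$ face by face. An entry $0$, $+$, $-$ contributes a factor $w$, $\frac1{1-t}$, $\frac{t}{1-t}$ respectively, so
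\[\Sigma=\frac{(-1)^d}{(1-t)^n}\,F_{\mc M}\Big(-\frac{1-st}{1-s},\,t\Big)=\frac{\sum_j h_j^{\mc M}(t)\,s^j}{(1-s)^d(1-t)^{n-d}}.\]
In the stated range it follows that
\[H_{j,k}(\mc M)=[s^jt^k]\,\frac{(1-st)^n}{(1-s)^{n-d}(1-t)^{d+1}}.\]
Saalsch\"{u}tz's identity (see \cite{GS}) states that
\[\sum_{j,k\geq0}\binom{a+k}{j}\binom{b+j}{k}x^jy^k=\frac{(1+x)^a(1+y)^b}{(1-xy)^{a+b+1}}.\]
With $a=d-n$, $b=-d-1$, $x=-s$ and $y=-t$ it shows that this coefficient is $u_{j,k}$.
\end{proof}

\subsection{Line bundles on a product of projective spaces}
Let $Y=\mb{P}^e\times\mb{P}^f$ over $\mb{C}$. The following facts come from the cohomology of projective space \cite[III.5]{hartshorne} and the K\"{u}nneth formula.

\begin{lemma}\label{bundles}
The line bundle $\mc O(p,q)$ has Euler characteristic $\binom{p+e}{e}\binom{q+f}{f}$. If $p,q\geq0$, it has cohomology only in degree $0$. If $-e\leq p<0$ or $-f\leq q<0$, it has no cohomology.
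\end{lemma}

Two consequences will be used. First, $H^0(\mc O(\alpha,k))$ has dimension $u_{e,k}$. Second, $\mc O(p,q)$ has no cohomology when $p,q<0$ and $p+q\geq -d-1$.

For a bounded complex of sheaves $\mc G$ on $Y$ we write $H^i(\mc G)$ for its hypercohomology and $\chi(\mc G)=\sum(-1)^i\dim H^i(\mc G)$. A term in homological degree $j$ is placed in cohomological degree $-j$.

\subsection{The labelled complex}
Let $R=\mb{C}[a_i,b_i : i\in V]$, graded by monomials. The {\em label} of a face $\sigma$ is
\[m_\sigma=\prod_{i\in\sigma^+}a_i\prod_{i\in\sigma^-}b_i.\]
Let $\Delta$ be either the whole sphere of an oriented matroid on $V$, or the closed hemisphere $\{\sigma_g\geq0\}$ of an affine oriented matroid on $V$. The {\em labelled complex} $C$ of $\Delta$ is the complex of free $R$-modules with a generator $[\sigma]$ of multidegree $m_\sigma$ in homological degree $\dim\sigma$ for each face of $\Delta$, and with
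\[\partial[\sigma]=\sum_\tau \varepsilon(\sigma,\tau)\,\frac{m_\sigma}{m_\tau}\,[\tau].\]
Here $\varepsilon$ denotes the cellular incidence numbers (compare \cite{BS,NPS}). The {\em augmented} complex $\widetilde C$ has an extra term $R$ in degree $-1$, with $\partial[v]=m_v$ for each vertex $v$. For $P,Q\subset V$ put
\[m(P,Q)=\prod_{i\notin P}a_i\prod_{i\notin Q}b_i.\]
The part of $\widetilde C$ in multidegree $m(P,Q)$ is the reduced cellular chain complex of $\Delta\cap\Delta(P,Q)$.

Now substitute for the $a_i$ linear forms on $\mb{P}^e$, any $e+1$ of which are independent. Substitute for the $b_i$ linear forms on $\mb{P}^f$, any $f+1$ of which are independent. A bounded complex $G$ of finitely generated multigraded free $R$-modules then becomes a complex $\mc G$ of vector bundles on $Y$. We include a twist, so that a generator of degree $p$ in the $a_i$ and degree $q$ in the $b_i$ becomes $\mc O(\alpha-p,k-q)$. This operation respects multigraded chain maps and homotopies. For $z\in Y$ let
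\[P_z=\{i : a_i(z)=0\},\qquad Q_z=\{i : b_i(z)=0\}.\]
Note that $|P_z|+|Q_z|\leq e+f=d$.

\begin{lemma}\label{local}
Suppose the generators of $G$ have squarefree multidegrees. If $H_j(G)$ vanishes in multidegree $m(P,Q)$ for all $P\subset P_z$ and $Q\subset Q_z$, then the $j$-th homology sheaf of $\mc G$ vanishes at $z$.
\end{lemma}

\begin{proof}
Let $R'$ be the polynomial ring in the $a_i$ with $i\in P_z$ and the $b_i$ with $i\in Q_z$. Let $G'$ be the complex over $R'$ obtained by setting all other variables equal to $1$. Each nonzero multigraded part of $G'$ is isomorphic to the part of $G$ in one of the stated multidegrees, so $H_j(G')=0$.

Trivialize the line bundles near $z$ and rescale the generators by the forms that do not vanish at $z$. This identifies the stalk $\mc G_z$ with $G'\otimes_{R'}\mc O_{Y,z}$. The forms that vanish at $z$ are part of a system of local coordinates, so $\mc O_{Y,z}$ is flat over $R'$.
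\end{proof}

The next lemma is the reason for our choice of $\alpha$. Let $L\subset C$ be the subcomplex generated by the faces of level at most $k$, and let $\mc L\subset\mc C$ be the corresponding complexes on $Y$.

\begin{lemma}[Splitting lemma]\label{split}
The map $H^i(\mc L)\to H^i(\mc C)$ is injective for every $i$. Moreover, $\chi(\mc L)$ equals $H_{e,k}(\mc M)$ if $\Delta$ is the sphere, and $H_{e,k}(B)$ if $\Delta$ is the closed hemisphere.
\end{lemma}

\begin{proof}
The face $\sigma$ contributes the summand $\mc O(\alpha-|\sigma^+|,k-|\sigma^-|)$ to $\mc C$. Let $\mc U\subset\mc C$ be formed by the faces with $|\sigma^+|\leq\alpha$. Like $\mc L$, it is a subcomplex, because $\sigma^+$ and $\sigma^-$ can only shrink when we pass to the boundary. No face belongs to both, since
\[|\sigma^+|+|\sigma^-|\geq n-d>\alpha+k.\]
The terms of the quotient $\mc C/(\mc L\oplus\mc U)$ are sums of line bundles $\mc O(p,q)$ with $p,q<0$ and
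\[p+q=\alpha+k-(n-|\sigma^0|)\geq -d-1.\]
By Lemma \ref{bundles} these have no cohomology. Therefore
\[H^i(\mc C)=H^i(\mc L)\oplus H^i(\mc U).\]

The second claim follows from Lemmas \ref{euler} and \ref{bundles}. In the affine case, the faces in $E$ have dimension $d-1-|\sigma^0|$, which accounts for the minus sign in $B=A-E$.
\end{proof}

\section{Proof of Theorem \ref{affine}}

The theorem rests on the following two-sided bound.

\begin{prop}\label{hbound}
For every uniform affine oriented matroid of dimension $d$ on $n$ elements,
\[0\leq H_{e,k}(B)\leq u_{e,k}\qquad\text{for all } 0\leq e\leq d \text{ and } 0\leq k\leq n-d-1.\]
\end{prop}

\begin{proof}
Let $\Delta$ be the closed hemisphere. Suppose $P,Q\subset V$ and $|P|+|Q|\leq d$. There is a face whose zero set is exactly $P\cup Q$, and after negating it if necessary we may assume that it is positive on $g$. By Lemma \ref{ball}, the complex $\Delta\cap\Delta(P,Q)=\Delta(P,Q\cup\{g\})$ is a ball.

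Lemma \ref{local} now shows that the augmented complex is exact at every point of $Y$. In other words, $\mc C$ is a resolution of $\mc O(\alpha,k)$. So $H^i(\mc C)=0$ for $i\neq0$, and $H^0(\mc C)$ has dimension $u_{e,k}$. By Lemma \ref{split}, $H^i(\mc L)=0$ for $i\neq 0$, and
\[H_{e,k}(B)=\chi(\mc L)=\dim H^0(\mc L)\]
lies between $0$ and $u_{e,k}$.
\end{proof}

\begin{corollary}\label{positive}
If $\mc M$ is a uniform oriented matroid of rank $d+1$ on $n$ elements, then $H_{j,k}(\mc M)\geq0$ for all $j$ and all $k\leq n-d-1$.
\end{corollary}

\begin{proof}
For $d=0$ we have $h_0^{\mc M}=F_{\mc M}$ and there is nothing to prove. Otherwise take a uniform extension of $\mc M$ by an element $g$, for instance a lexicographic one \cite[Section 7.2]{OMS}. Its two sides are affine oriented matroids, with affine faces $A^+$ and $A^-$ and a common set $E$. A face of $\mc M$ appears either in exactly one of $A^+,A^-$ and not in $E$, or in all three sets. Hence
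\[F_{\mc M}=F_{A^+}+F_{A^-}-F_E=F_{A^+}+F_{B^-}.\]
The proof of Lemma \ref{DS} showed that $h_j^{A^+}=h_{d-j}^{B^+}$. Thus $H_{j,k}(\mc M)=H_{d-j,k}(B^+)+H_{j,k}(B^-)$, and both terms are nonnegative.
\end{proof}

We can now count the affine vertices of level at most $k$. No member of $E$ has $d$ zeros in $V$, so by \eqref{faces} their number is $\sum_{j=0}^dH_{j,k}(B)$. Put $r=\lfloor (d-1)/2\rfloor$. Summing the second identity of Lemma \ref{DS} over $j\leq r$ gives
\[\sum_{j=0}^{r}H_{d-j,k}(B)=\sum_{j=0}^{r}H_{j,k}(B)-\sum_{\ell=0}^k\,[y^\ell]\,\frac{q_r(y)}{1-y}.\]
Every term of the last sum is nonnegative, by Corollary \ref{positive} applied to the contraction by $g$. Therefore
\[\sum_{j=0}^dH_{j,k}(B)\ \leq\ \sum_{j=0}^{\lfloor d/2\rfloor}H_{j,k}(B)+\sum_{j=0}^{r}H_{j,k}(B).\]
By Proposition \ref{hbound} and \eqref{cyclic}, the right side is at most $c_k(n,d)$. \qed

\section{Proof of Theorem \ref{sphere}}\label{secsphere}

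\subsection{The exact bound}
Assume $n>(d+2)k$. We will show that
\begin{equation}\label{goal}
H_{e,k}(\mc M)\leq u_{e,k}\qquad\text{for all } 0\leq e\leq d.
\end{equation}
This suffices. The assumption also holds for every smaller $k$, the coefficients in \eqref{faces} are nonnegative, and $H_{j,k}(\mc M)=H_{d-j,k}(\mc M)$. So by Lemma \ref{neighborly} each term of \eqref{faces} is at most the corresponding term for a neighborly oriented matroid.

Let $\Delta$ be the whole sphere. The complex $\mc C$ is no longer a resolution, so we treat the positive and the nonpositive degrees of $H^*(\mc L)$ separately.

{\em Positive degrees.} Let $|P|+|Q|\leq d$. By Lemma \ref{ball}, $\Delta(P,Q)$ is a ball unless $P=Q$, in which case it is a sphere of dimension $d-|P|$. By Lemma \ref{local}, the $j$-th homology sheaf of the augmented complex is therefore zero for $j=-1$, and for $j\geq0$ it is supported where at least $d-j$ of the $a_i$ vanish. This set has dimension at most $j$, so the sheaf has no cohomology above degree $j$.

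It follows that the augmented complex has no hypercohomology in positive degrees. Neither does $\mc O(\alpha,k)$, and hence neither does $\mc C$. Lemma \ref{split} gives
\begin{equation}\label{posdeg}
H^i(\mc L)=0\qquad\text{for } i>0.
\end{equation}

{\em Nonpositive degrees.} Let $I\subset R$ be the ideal generated by the labels of the vertices of level at most $k$, and let $T$ be its Taylor resolution (see \cite{BS}). In homological degree $i$ it has one generator for each set of $i+1$ such vertices, and the multidegree of the generator is the least common multiple of their labels. Since $T$ is a resolution, the identity on vertices extends to a multigraded chain map $L\to T$.

We claim that the identity on these vertices also extends to a multigraded chain map $\psi:T\to C$. Suppose $\psi$ is defined below degree $i\geq1$, and let $t$ be a generator of degree $i$ and multidegree $m(P,Q)$. Then $\psi(\partial t)$ is a reduced $(i-1)$-cycle of $\Delta(P,Q)$, and we can define $\psi(t)$ if it is a boundary. By Lemma \ref{ball} this can fail only if $i\leq d+1$ and $|P\cup Q|=d+1-i$. Every element outside $Q$ is negative on one of the $i+1$ vertices that define $t$, so a failure would give
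\begin{equation}\label{count}
n\leq (i+1)k+d+1-i.
\end{equation}
The right side is at most $(d+2)k$ if $k\geq1$, and at most $d$ if $k=0$. Both are impossible, and the claim follows.

A generator of $L$ has a multidegree $m(P,Q)$ with $|Q|\geq n-k>d$. The complex $\Delta(P,Q)$ is then nonempty, and so it is a ball. Thus a chain homotopy from the composite $L\to T\to C$ to the inclusion $L\subset C$ can be constructed one generator at a time.

Pass to $Y$. By Lemma \ref{local}, $\mc T$ is a resolution of a subsheaf $\mc I\subset\mc O(\alpha,k)$. The injection of Lemma \ref{split} therefore factors as
\[H^i(\mc L)\longrightarrow H^i(\mc I)\longrightarrow H^i(\mc C).\]
We conclude that $H^i(\mc L)=0$ for $i<0$ and that $\dim H^0(\mc L)\leq\dim H^0(\mc I)\leq u_{e,k}$. Together with \eqref{posdeg} and Lemma \ref{split}, this proves \eqref{goal}.

\subsection{The general bound}
Let $v$ be the number of vertices of level at most $k$. Extend $\mc M$ uniformly by an element $g$. Every vertex of $\mc M$ is an affine vertex on one of the two sides of $g$, so Theorem \ref{affine} gives $v\leq 2c_k(n,d)$.

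We may also let an element $p\in V$ play the role of $g$. Then at most $c_k(n-1,d)\leq c_k(n,d)$ of the $v$ vertices are positive on $p$. Each of them is positive on at least $n-d-k$ elements, so $(n-d-k)v\leq n\,c_k(n,d)$. \qed

Finally we check that Theorem \ref{affine} is sharp for $n>(d+2)k$. It is enough to show that the vertices of level at most $k$ of the cyclic arrangement lie in an open hemisphere, which can then be taken generic and used as an affine chart. If they do not, Carath\'{e}odory's theorem gives $i+1\leq d+2$ of them which are minimally positively dependent. At most $d+1-i$ of the $n$ linear forms vanish on all of these, and every other form is negative on one of them. This gives \eqref{count}, which is impossible.

\section{Arrangements of halfspaces}\label{sechalf}

\subsection{Proof of Corollary \ref{bary}}
The vectors $\lambda\in\mb{R}^P$ with $\sum\lambda_p=1$ and $\sum\lambda_p\,p=x$ form an affine space of dimension $n-d-1$. The halfspaces $\lambda_p\geq0$ are in general position in it. Their vertices correspond to the $d$-simplices spanned by $P$, and the level of a vertex is the number of negative barycentric coordinates of $x$. So (1) is a case of Theorem \ref{affine}.

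For (2), apply (1) to a sample of $n$ points and take expectations. The probability in question is at most $c_k(n,n-d-1)/\binom{n}{d+1}$. In the cyclic arrangement of dimension $n-d-1$, each set $i_0<\dots<i_d$ is the support of two opposite vertices, with signs $\pm(-1)^{i_m-m}$ for $m=0,\dots,d$. For a random set these signs become independent and uniform as $n\to\infty$. Hence the ratio tends to $2\cdot2^{-(d+1)}\sum_{i\leq k}\binom{d+1}{i}$. \qed

\subsection{An elementary proof of Conjecture \ref{GUBC}(a)}
For halfspaces, the same monomials give a proof by linear algebra alone. It follows the outline of Wagner \cite{wagner}, who extended the proof of the upper bound theorem by Alon and Kalai \cite{AK}. The factor $2$ disappears because all the monomials are placed in one small space.

Let the halfspaces be $z_i\geq0$, and let $c$ be a generic linear function. At a vertex $v$ with zero set $D$ we have
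\[c-c(v)=\sum_{i\in D}\lambda_iz_i\]
with all $\lambda_i\neq0$. Split $D=D^+\cup D^-$ according to the sign of $\lambda_i$, and call $|D^-|$ the {\em index} of $v$.

Fix $0\leq e\leq d-1$. Choose generic linear forms $a_i$ in the variables $x_0,\dots,x_e$ and generic linear forms $b_i$ in the variables $x_0,\dots,x_d$. If $w$ is a vertex of level at most $k$, then its label $m_w$ becomes a form of degree $n-d$ which has degree at most $k$ in $x_{e+1},\dots,x_d$. The space of such forms has dimension
\[J(e)=\sum_{\ell=0}^k\binom{\ell+d-e-1}{\ell}\binom{n-d-\ell+e}{e}.\]

If $v$ has index at most $e$, then the equations $a_i=0$ for $i\in D^-$ and $b_i=0$ for $i\in D^+$ define a single point $p_v\in\mb{P}^d$. None of the other forms vanishes there, so $m_v(p_v)\neq0$. If $c(w)<c(v)$, then $\lambda_iz_i(w)<0$ for some $i\in D$. Either $i\in D^-\cap w^+$ or $i\in D^+\cap w^-$, and in both cases $m_w(p_v)=0$. Thus the matrix $(m_w(p_v))$ is triangular with nonzero diagonal. It follows that at most $J(e)$ vertices have level at most $k$ and index at most $e$.

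The remaining vertices have index at most $d-1-e$ with respect to $-c$. So there are at most $J(e)+J(d-1-e)$ vertices of level at most $k$ in total. For $e=\lfloor d/2\rfloor$ this number is $c_k(n,d)$. Indeed, a vertex of the cyclic arrangement is a polynomial with $d$ roots among $1,\dots,n$. The other $n-d$ integers are distributed over $d+1$ gaps of alternating sign, and either $d-e$ or $e+1$ of the gaps are negative, according to the sign of the polynomial. These two cases contribute $J(e)$ and $J(d-1-e)$. \qed

\begin{thebibliography}{99}

\bibitem{AG} N.~Alon and E.~Gy\H{o}ri, The number of small semispaces of a finite set of points in the plane, {\em J. Combin. Theory Ser. A} 41 (1986), 154--157.

\bibitem{AK} N.~Alon and G.~Kalai, A simple proof of the upper bound theorem, {\em European J. Combin.} 6 (1985), 211--214.

\bibitem{barany} I.~B\'{a}r\'{a}ny, A generalization of Carath\'{e}odory's theorem, {\em Discrete Math.} 40 (1982), 141--152.

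\bibitem{BS} D.~Bayer and B.~Sturmfels, Cellular resolutions of monomial modules, {\em J. Reine Angew. Math.} 502 (1998), 123--140.

\bibitem{OMS} A.~Bj\"{o}rner, M.~Las Vergnas, B.~Sturmfels, N.~White and G.~M.~Ziegler, {\em Oriented Matroids}, 2nd ed., Cambridge University Press, 1999.

\bibitem{CS} K.~L.~Clarkson and P.~W.~Shor, Applications of random sampling in computational geometry, II, {\em Discrete Comput. Geom.} 4 (1989), 387--421.

\bibitem{eckhoff} J.~Eckhoff, Helly, Radon, and Carath\'{e}odory type theorems, in {\em Handbook of Convex Geometry}, North-Holland, 1993, 389--448.

\bibitem{ES} D.~Eisenbud and F.-O.~Schreyer, Betti numbers of graded modules and cohomology of vector bundles, {\em J. Amer. Math. Soc.} 22 (2009), 859--888.

\bibitem{folkman} J.~Folkman and J.~Lawrence, Oriented matroids, {\em J. Combin. Theory Ser. B} 25 (1978), 199--236.

\bibitem{GS} I.~Gessel and D.~Stanton, Short proofs of Saalsch\"{u}tz's and Dixon's theorems, {\em J. Combin. Theory Ser. A} 38 (1985), 87--90.

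\bibitem{hartshorne} R.~Hartshorne, {\em Algebraic Geometry}, Springer, 1977.

\bibitem{holmsen} A.~F.~Holmsen, A combinatorial version of the colorful Carath\'{e}odory theorem, arXiv:1305.3960 (2013).

\bibitem{linhart} J.~Linhart, The upper bound conjecture for arrangements of halfspaces, {\em Beitr\"{a}ge Algebra Geom.} 35 (1994), 29--35.

\bibitem{mcmullen} P.~McMullen, The maximum numbers of faces of a convex polytope, {\em Mathematika} 17 (1970), 179--184.

\bibitem{mulmuley} K.~Mulmuley, Dehn--Sommerville relations, upper bound theorem, and levels in arrangements, in {\em Proc. 9th Annual Symposium on Computational Geometry}, 1993, 240--246.

\bibitem{NPS} I.~Novik, A.~Postnikov and B.~Sturmfels, Syzygies of oriented matroids, {\em Duke Math. J.} 111 (2002), 287--317.

\bibitem{peck} G.~W.~Peck, On $k$-sets in the plane, {\em Discrete Math.} 56 (1985), 73--74.

\bibitem{SW} E.~Streltsova and U.~Wagner, Sublevels in arrangements and the spherical arc crossing number of complete graphs, preprint, 2025.

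\bibitem{wagner} U.~Wagner, On a geometric generalization of the upper bound theorem, in {\em Proc. 47th IEEE Symposium on Foundations of Computer Science}, 2006, 635--645.

\bibitem{WW} U.~Wagner and E.~Welzl, A continuous analogue of the upper bound theorem, {\em Discrete Comput. Geom.} 26 (2001), 205--219.

\bibitem{welzl} E.~Welzl, Entering and leaving $j$-facets, {\em Discrete Comput. Geom.} 25 (2001), 351--364.

\end{thebibliography}

\end{document}
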